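\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=3cm]{geometry}

\title[The generalized Constantin--Lax--Majda equation]{
  Critical thresholds and global regularity for the generalized
  Constantin--Lax--Majda equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\def\pa{\partial}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\arccot}{arccot}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We study the generalized Constantin--Lax--Majda equation on the circle,
in which vortex stretching competes with advection of strength $a$.
We prove that for $a\ge80$ every smooth initial datum leads to a global
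smooth solution, with no condition on size, sign or symmetry. Solutions
of mean zero decay uniformly. This confirms the prediction of Okamoto,
Sakajo and Wunsch that sufficiently strong advection prevents blowup.
For a class of odd data, we obtain global regularity for all $a>1$.
The proofs compare the dynamics along characteristic paths with a
critical threshold in the phase plane.
\end{abstract}

\maketitle

\section{Introduction}
One-dimensional models of the vorticity equation have been used since the
1980s to examine singularity formation in incompressible fluids. They
isolate two effects: the stretching of vorticity, and its advection by
the flow.

The first such model is due to Constantin, Lax and Majda \cite{CLM}. It
retains only the stretching, and its explicit solutions blow up in finite
time. De Gregorio \cite{DG} restored the advection. Okamoto, Sakajo and
Wunsch \cite{OSW} gave it a weight $a\in\R$, which leads to the
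\emph{generalized Constantin--Lax--Majda equation}
\begin{equation}\label{eq:main}
  \pa_t\omega+a\,u\,\pa_x\omega=\omega\,\pa_xu,\qquad \pa_xu=H\omega.
\end{equation}
We work on the circle $\T=\R/2\pi\mathbb Z$. The Hilbert transform $H$ is
the Fourier multiplier $-i\sgn n$, and $u$ is normalized to have mean
zero. The two original models correspond to $a=0$ and $a=1$.

Much is known about blowup. It occurs for $a<0$, where advection
cooperates with stretching \cite{CCF,CC}. On the real line, Elgindi and
Jeong \cite{EJ} found smooth self-similar blowup for small $a>0$, and
blowup from H\"older continuous data for every $a$. Still on the line,
self-similar blowup profiles exist for all $a\le1$ \cite{HQWW}, and smooth
compactly supported data can blow up at $a=1$ \cite{CHH}. On the circle,
Chen \cite{Chen1} proved blowup from smooth data for $a$ slightly less
than $1$.

Global regularity has been obtained for special data. For $a=1$ on the
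circle, this includes data near the ground state \cite{JSS,LLR}, data of
one sign \cite{LLR}, and odd data with one sign on a half period
\cite{Chen2}. For $a$ slightly larger than $1$, global decaying solutions
are constructed in \cite{Chen1}. Recently, Hou, Qin and Song \cite{HQS}
studied odd solutions on the line. They found a transition from blowup to
decay at $a=3/2$, near a branch of special profiles. They also proved
global regularity for $a\ge2$, for odd compactly supported data that are
nonpositive on the positive half-line and satisfy a compressive condition
at each interior zero.

A basic question is \emph{whether strong enough advection makes every
smooth solution global}. A positive answer was conjectured in \cite{OSW}
on numerical grounds, and was proved there for the limiting equation
$a=\infty$, which has no stretching term. To our knowledge, it has not
been established for any finite $a$. Our first result gives such an answer.

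\begin{theorem}\label{thm:global}
Let $a\ge80$, and let $k\ge2$ be an integer. For every
$\omega_0\in H^k(\T)$, equation \eqref{eq:main} has a unique global solution
\begin{equation}\label{eq:reg}
  \omega\in C\big([0,\infty);H^k(\T)\big)\cap
  C^1\big([0,\infty);H^{k-1}(\T)\big)
\end{equation}
with $\omega(0,\cdot)=\omega_0$.
\end{theorem}

\begin{remark}
The lower bound on $a$ does not depend on the data. In particular,
$\omega_0$ may be arbitrarily large, and may have infinitely many zeros of
any order. The number $80$ is not optimized.
\end{remark}

The second result describes the large time behavior.

\begin{theorem}\label{thm:decay}
In the setting of Theorem \ref{thm:global}, suppose that $\omega_0$ has
mean zero. Then there is a constant $C$, depending on $a$ and $\omega_0$,
such that for all $t\ge0$
\[
  \|\omega(t,\cdot)\|_{L^\infty}+\max_x\pa_xu(t,x)\le C(1+t)^{-\beta},
  \qquad \beta=\frac{a-74}{a-37}.
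\]
\end{theorem}

For a class of odd data, we can treat every $a>1$.

\begin{theorem}\label{thm:odd}
Let $a>1$, and let $k\ge2$ be an integer. Suppose $\omega_0\in H^k(\T)$ is
odd, and
\begin{equation}\label{eq:compress}
  H\omega_0(x)\le0\quad\text{for every $x\in(0,\pi)$ with $\omega_0(x)=0$.}
\end{equation}
Then \eqref{eq:main} has a global solution satisfying \eqref{eq:reg}.
\end{theorem}

\begin{remark}
Condition \eqref{eq:compress} is modeled on the one in \cite{HQS}, but we
do not ask $\omega_0$ to have one sign on $(0,\pi)$. It holds trivially if
$\omega_0$ has no zero there. In view of the blowup in \cite{Chen1}, the
value $a=1$ is the natural endpoint. We do not settle the case of general
data with $1\le a<80$, nor the problem on the line.
\end{remark}

Our approach comes from the work of Hamori and Tan \cite{HT} on nonlocal
traffic flow. They follow the density and its slope along a characteristic
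path. The pair solves a planar system in which the nonlocal term is only a
positive factor. Hence the phase portrait is local, and particular
trajectories serve as \emph{critical thresholds}. For \eqref{eq:main}, the
pair $(\omega,\pa_xu)$ also solves a planar system, up to a single nonlocal
term. That term has a sign, so a trajectory of the local system still
provides a threshold that cannot be crossed from below.

The new difficulty is that all nontrivial data of mean zero have points
above the threshold, and we must show that they do not blow up. We do so
by coupling the excess over the threshold with a pointwise measure of the
roughness of $\omega$. Expansion of the flow reduces the roughness. The
nonlocal effects that increase the roughness also reduce the excess. For
large $a$, a suitable product of the two obeys a maximum principle.

The paper proceeds as follows. Section \ref{sec:lwp} reduces global
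regularity to an upper bound on $\pa_xu$. In Section \ref{sec:thresholds},
we construct the threshold and derive the dynamics of the roughness.
Section \ref{sec:gwp} contains the maximum principle and the proofs of the
three theorems.

\section{Local wellposedness and regularity criteria}\label{sec:lwp}

\begin{theorem}[Local wellposedness]\label{thm:lwp}
Let $a\in\R$, let $k\ge2$ be an integer, and let $\omega_0\in H^k(\T)$.
Then \eqref{eq:main} has a unique maximal solution
\[
  \omega\in C\big([0,T_*);H^k(\T)\big)\cap C^1\big([0,T_*);H^{k-1}(\T)\big).
\]
If $T_*<\infty$, then $\pa_xu$ is not bounded from above on
$[0,T_*)\times\T$.
\end{theorem}

Existence and uniqueness follow from the standard energy method, with a
time of existence that depends only on $a$ and $\|\omega_0\|_{H^k}$; see
\cite{OSW}. The criterion is a variant of that of Beale, Kato and Majda
\cite{BKM}. We recall its proof.

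\subsection{A priori bounds}
Since $H$ is skew-adjoint,
$\frac{d}{dt}\int_\T\omega\,dx=(1+a)\int_\T\omega H\omega\,dx=0$.
We denote the conserved mean of $\omega$ by $m$.

The characteristic paths are defined by
\[
  \pa_tX(t,x)=a\,u(t,X(t,x)),\qquad X(0,x)=x.
\]
A dot denotes the time derivative along a path. With the notation
\[
  d=\pa_xu,
\]
equation \eqref{eq:main} reads $\dot\omega=d\,\omega$. Thus the zeros of
$\omega$ are transported by the flow. Moreover, if $d\le B$ on
$[0,T)\times\T$ with $B\ge0$, then
\begin{equation}\label{eq:sup}
  \|\omega(t,\cdot)\|_{L^\infty}\le e^{Bt}\|\omega_0\|_{L^\infty},
  \qquad t<T.
\end{equation}

\subsection{Proof of the regularity criterion}
Differentiate \eqref{eq:main} $j\le k$ times and integrate against
$\pa_x^j\omega$. The top order transport term is integrated by parts. The
other terms contain products $\pa_x^id\,\pa_x^{j-i}\omega$ with
$0\le i\le j$, to which the Gagliardo--Nirenberg inequalities apply. We get
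\[
  \frac{d}{dt}\|\omega\|_{H^k}^2\le
  C\big(\|\omega\|_{L^\infty}+\|d\|_{L^\infty}\big)\|\omega\|_{H^k}^2.
\]
We also have the logarithmic estimate
$\|H\omega\|_{L^\infty}\le
C\big(1+\|\omega\|_{L^\infty}\log(e+\|\omega\|_{H^k})\big)$.
If $T_*<\infty$ and $d$ is bounded from above, then \eqref{eq:sup} and
Gr\"onwall's inequality bound $\|\omega\|_{H^k}$ on $[0,T_*)$. This
contradicts the maximality of $T_*$.

\section{Critical thresholds}\label{sec:thresholds}
From now on, $a\ge0$ and $\omega$ is the solution given by Theorem
\ref{thm:lwp}. The functions $\omega$ and $d$ are $C^1$ in $(t,x)$. By the
definition of $H$,
\begin{equation}\label{eq:z}
  z\coloneqq d-i\omega=-im+\sum_{n\ge1}z_ne^{inx},\qquad
  \sum_{n\ge1}n|z_n|<\infty.
\end{equation}
So $z(t,\cdot)$ extends holomorphically to the upper half-plane. Both $z$
and its derivative are bounded, and continuous up to the real axis.

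We begin with the dynamics of $(\omega,d)$. The positivity of the
commutator $F$ below is known; see \cite{BKP,SV}. We include the proof
because we need the formula.

\begin{lemma}\label{lem:ode}
Along each characteristic path,
\begin{equation}\label{eq:ode}
  \begin{cases}
    \,\dot\omega=d\,\omega,\\
    \,\dot d=\frac12\big(d^2-\omega^2+m^2\big)-aF,
  \end{cases}
\end{equation}
where $F=H(u\,\pa_x\omega)-u\,H\pa_x\omega$. At each point $x$,
\begin{equation}\label{eq:F}
  F=4\int_0^\infty\eta\,|b(\eta)|^2\,d\eta\ge0,\qquad
  b(\eta)\coloneqq i\sum_{n>\eta}\hat u_ne^{inx}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:z}, the function $z^2+m^2$ has only positive frequencies.
Hence $H(d\,\omega)=\frac12(d^2-\omega^2+m^2)$. Applying $H$ to
\eqref{eq:main} gives \eqref{eq:ode}.

Since $\hat\omega_l=-|l|\hat u_l$ for $l\ne0$, we have
\[
  F=\sum_{n,l\ne0}l^2\big(1-\sgn(l)\sgn(n+l)\big)\hat u_n\hat u_l\,e^{i(n+l)x}.
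\]
The factor in parentheses equals $2$ if $nl<0$ and $|n|>|l|$. It equals $1$
if $n=-l$, and vanishes otherwise. Therefore
\[
  F=2\sum_{n,l\ge1}\min(n,l)^2\,\hat u_n\overline{\hat u_l}\,e^{i(n-l)x},
\]
which is \eqref{eq:F}.
\end{proof}

\subsection{The threshold function $\kappa$}
If $F$ is removed, \eqref{eq:ode} becomes a local planar system for which
the axis $\omega=0$ is invariant. We call a trajectory on its upper half a
\emph{threshold function}. This is a solution of
\begin{equation}\label{eq:kappa}
  \kappa'=\tfrac12\big(\kappa^2+m^2\big),\qquad \kappa\ge0,
\end{equation}
on some time interval. By \eqref{eq:ode}, the excess $V=d-\kappa$ satisfies
\begin{equation}\label{eq:V}
  \dot V\le\big(\tfrac12V+\kappa\big)V-aF.
\end{equation}
Consequently, the subcritical region $\{d\le\kappa\}$ is forward invariant
along every path.

When $m=0$, the threshold functions are $\kappa=0$ and $\kappa=2/(T-t)$.
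The other trajectories of the local system are circles through the origin,
and they also act as barriers.

\begin{lemma}\label{lem:phase}
Let $m=0$, and consider a path on which $\omega\neq0$.
\begin{itemize}
\item[(a).] The quantity $(d^2+\omega^2)/|\omega|$ is nonincreasing as long
  as $d\ge0$.
\item[(b).] $\int_0^{T_*}|\omega|\,dt\le2\pi$.
\item[(c).] If $d\le B$ on $[t_0,t_1]$ and $|\omega(t_0)|\le B$, then
  $|\omega|\le2B$ on $[t_0,t_1]$.
\end{itemize}
\end{lemma}
\begin{proof}
From \eqref{eq:ode} we compute
\[
  \frac{d}{dt}\,\frac{d^2+\omega^2}{|\omega|}=-\frac{2aF}{|\omega|}\,d,
  \qquad
  \frac{d}{dt}\arccot\frac{d}{|\omega|}
  =\frac{|\omega|}2+\frac{aF|\omega|}{d^2+\omega^2}.
\]
This gives (a) and (b), as $\arccot$ takes values in $(0,\pi)$.

For (c), let $t_2$ be the first time at which $|\omega|$ attains its maximum
over $[t_0,t_1]$. We may assume $|\omega(t_2)|>B$. The region $\{d\le0\}$ is
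invariant, and $|\omega|$ does not increase there. So $d>0$ on $[t_0,t_2)$.
Pick $s\in[t_0,t_2)$ with $|\omega(s)|=B$. Then (a) yields
$|\omega(t_2)|\le(d(s)^2+B^2)/B\le2B$.
\end{proof}

It follows that blowup can only be driven by a zero of $\omega_0$. The next
statement is close in spirit to the Lagrangian argument in \cite{HQS}. It
is used only for Theorem \ref{thm:odd}.

\begin{proposition}\label{prop:zero}
Let $m=0$ and $T_*<\infty$. Then there is $x_0$ such that $\omega_0(x_0)=0$
and
\[
  d(t,X(t,x_0))\ge\frac{2}{T_*-t},\qquad\forall~t\in[0,T_*).
\]
\end{proposition}
\begin{proof}
Let $E_t$ be the compact set of $x\in\T$ with $d(t,X(t,x))\ge2/(T_*-t)$. If
$x\notin E_{t_0}$, then at time $t_0$ its path lies below a threshold
$2/(T-t)$ with $T>T_*$, and it stays below. So the sets $E_t$ decrease in
$t$. If some $E_{t_0}$ were empty, a single $T>T_*$ would work for all $x$,
contrary to Theorem \ref{thm:lwp}. Hence there is a point $x_0$ in all the
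$E_t$. Along its path, $d>0$ and $d\to+\infty$. Since
$(d^2+\omega^2)/|\omega|\ge2d$, Lemma \ref{lem:phase}(a) rules out
$\omega_0(x_0)\neq0$.
\end{proof}

\subsection{The roughness function $R$}
Fix $(t,x)$ and suppress $t$. For $h\in\R$, define the increments
\[
  g(h)=\omega(x+h)-\omega(x),\qquad v(h)=d(x+h)-d(x),
\]
and set
\[
  \zeta(h)=v(h)-ig(h),\qquad
  f(h)=\frac{u(x+h)-u(x)}{h}-d(x)=\frac1h\int_0^hv(r)\,dr.
\]
All four functions are $O(\min(|h|,1))$. Let $\nu$ be the measure
$h^{-2}dh$ on $\R$, and let $\|\cdot\|_3$ be the norm of $L^3(\nu)$. Note that
$\nu\{|h|\ge r\}=2/r$. We define the \emph{roughness} of $\omega$ at $x$ by
\[
  R(x)=\int_\R g^2\,d\nu.
\]
Up to a constant, $R$ is the dissipation density that appears in nonlinear
maximum principles for $(-\Delta)^{1/2}$, see \cite{CV}. Cancellations of
$H$ against singular weights, such as the first two below, also play a role
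in \cite{CHH}.

\begin{lemma}\label{lem:R}
The following hold at each $x$.
\begin{itemize}
\item[(a).] $\int v^2d\nu=R$, \ $\int vg\,d\nu=0$, \ and \
  $\int vg^2d\nu=\frac13\int v^3d\nu$.
\item[(b).] $\|g\|_3\le\sqrt3\,\|v\|_3$.
\item[(c).] $R\ge\pi d^2$.
\item[(d).] $v(h)^2\le\frac2\pi|h|\sqrt{R(x)R(x+h)}$ for all $h\in\R$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{eq:z}, $\zeta(h)=z(x+h)-z(x)$ is holomorphic in the upper
half-plane, where $|\zeta(h)|\le C\min(|h|,1)$. Cauchy's theorem gives
$\int\zeta^2d\nu=\int\zeta^3d\nu=0$. Taking real and imaginary parts, we
obtain (a).

The map $h=-1/w$ preserves the upper half-plane and turns $\nu$ into the
Lebesgue measure. The function $\zeta(-1/w)$ is $O(\min(1,|w|^{-1}))$, so it
belongs to the Hardy space of exponent $3$. Its real and imaginary parts
are therefore conjugate functions on $\R$. The norm of the Hilbert
transform on $L^3(\R)$ is $\cot(\pi/6)=\sqrt3$, by \cite{Pich}. This proves
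(b).

For (c), write
\[
  \frac{\zeta(h)}h=i\int_0^\infty
  \Big(\sum_{n>\eta}z_ne^{inx}\Big)e^{i\eta h}\,d\eta.
\]
For $0<\eta<1$, the sum has real part $d(x)$. By (a) and Plancherel's
theorem, $2R=\int|\zeta|^2d\nu\ge2\pi d^2$.

For (d), let $y=x+h\ne x$ and $\delta=z(y)-z(x)$. Put
$\phi_x(s)=(z(s)-z(x))/(s-x)$, and define $\phi_y$ likewise. Then
$\|\phi_x\|_{L^2(\R)}^2=2R(x)$. For real $s\neq x,y$,
\[
  \im\big(\phi_x(s)\overline{\phi_y(s)}\big)
  =-\im\frac{\bar\delta\,\phi_x(s)}{s-y}.
\]
As $\phi_x$ is holomorphic in the upper half-plane and decays at infinity,
\[
  \mathrm{p.v.}\int_\R\frac{\phi_x(s)}{s-y}\,ds=\pi i\,\phi_x(y)
  =\frac{\pi i\,\delta}h.
\]
Thus $\im\int_\R\phi_x\overline{\phi_y}\,ds=-\pi|\delta|^2/h$. We conclude
by the Cauchy--Schwarz inequality and $|v(h)|\le|\delta|$.
\end{proof}

The function $f$ compares the rate of expansion of the segment $[x,x+h]$
with the rate at $x$. The next lemma controls it by the same quantity $F$
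that lowers $d$ in \eqref{eq:ode}.

\begin{lemma}\label{lem:f}
At each $x$,
\[
  \int_\R\big(|f|-5\sqrt F\big)_+^3\,d\nu\le\frac1{288}\sqrt F\,R.
\]
\end{lemma}
\begin{proof}
Using $(e^{inh}-1)/h=i\int_0^ne^{i\eta h}d\eta$, we get
\begin{equation}\label{eq:fb}
  f(h)=2\re\int_0^\infty b(\eta)\big(e^{i\eta h}-1\big)\,d\eta,
\end{equation}
with $b$ as in \eqref{eq:F}. If $F=0$, then $f\equiv0$ and there is nothing
to prove. So assume $F>0$, in which case $R>0$. Since $v=f+hf'$, an
integration by parts and Plancherel's theorem give
\[
  R=\int_\R\Big(\frac fh+f'\Big)^2dh
  =2\int_\R\frac{f^2}{h^2}\,dh+\int_\R(f')^2\,dh
  \ge4\pi\int_0^\infty\eta^2|b|^2\,d\eta.
\]
Set $N=R/(\pi F)$. Then $\int_0^\infty(\eta+\eta^2/N)|b|^2d\eta\le F/2$.
Applying the Cauchy--Schwarz inequality to \eqref{eq:fb}, we find
\[
  f(h)^2\le4F\,I(N|h|),\qquad
  I(s)\coloneqq\int_0^\infty\frac{1-\cos s\tau}{\tau(1+\tau)}\,d\tau.
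\]
Insert $\frac1{\tau(1+\tau)}=\int_0^\infty(1-e^{-r})e^{-r\tau}dr$, and use
$1-e^{-r}\le\min(r,1)$. This gives
\[
  I(s)=\int_0^\infty\frac{(1-e^{-r})\,s^2}{r(r^2+s^2)}\,dr
  \le1+\frac12\log(1+s^2).
\]
Let $\lambda\ge5\sqrt F$. If $|f(h)|>\lambda$, then
$1+N^2h^2>e^{\lambda^2/(2F)-2}\ge2$, and so
$N|h|>2^{-1/2}e^{\lambda^2/(4F)-1}$. It follows that
\[
  \nu\{|f|>\lambda\}\le2\sqrt2\,N\,e^{1-\lambda^2/(4F)}
  \le\frac RF\,e^{1-\lambda^2/(4F)}.
\]
Take $\lambda=5\sqrt F+s$ and integrate in $s$:
\[
  \int_\R\big(|f|-5\sqrt F\big)_+^3\,d\nu
  \le\frac RF\,e^{-21/4}\int_0^\infty3s^2e^{-5s/(2\sqrt F)}\,ds
  =\frac{48}{125}\,e^{-21/4}\sqrt F\,R.
\]
Finally, $288\cdot\frac{48}{125}<111<e^{21/4}$.
\end{proof}

We can now estimate the dynamics of $R$.

\begin{proposition}\label{prop:R}
The function $R(t,X(t,x))$ and its time derivative are continuous in
$(t,x)$. Along each path,
\begin{equation}\label{eq:Rdot}
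  \dot R\le\Big(11a\sqrt F-(a-2)d\Big)R+\frac{2(a+2)}3\int_\R v_+^3\,d\nu.
\end{equation}
\end{proposition}
\begin{proof}
Lift the flow to $\R$, and parametrize $h=X(t,x+r)-X(t,x)$ by $r\in\R$. For
fixed $r$, with $d$ and $\omega$ evaluated at $X(t,x)$, we have
\[
  \pa_th=a(d+f)h,\qquad \pa_t\pa_rh=a(d+v)\,\pa_rh,\qquad
  \pa_tg=(d+v)g+\omega v.
\]
Now $R=\int_\R g^2h^{-2}\pa_rh\,dr$. On compact time intervals the flow is
bi-Lipschitz, so the integrand and its time derivative are
$O(\min(1,r^{-2}))$. Dominated convergence gives the stated continuity and
the identity
\[
  \dot R=-(a-2)d\,R+2\omega\int vg\,d\nu+(a+2)\int vg^2d\nu-2a\int fg^2d\nu.
\]
By Lemma \ref{lem:R}(a), the first integral vanishes, and
\begin{equation}\label{eq:cubic}
  (a+2)\int vg^2d\nu=\frac{2(a+2)}3\int v_+^3d\nu-\frac{a+2}3\|v\|_3^3.
\end{equation}
For the last integral, put $Y=\|(|f|-5\sqrt F)_+\|_3$. We apply H\"older's
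inequality, Lemma \ref{lem:R}(b), the elementary bound
$6s^2Y\le\frac13s^3+288Y^3$ for $s\ge0$, and Lemma \ref{lem:f}:
\[
  2\int|f|g^2d\nu\le10\sqrt F\,R+6\|v\|_3^2\,Y
  \le11\sqrt F\,R+\frac13\|v\|_3^3.
\]
After multiplication by $a$, the cubic term is absorbed by the negative
term in \eqref{eq:cubic}. This proves \eqref{eq:Rdot}.
\end{proof}

\section{Global behaviors of solutions}\label{sec:gwp}
The following maximum principle controls the part of the solution that
lies above a threshold.

\begin{theorem}\label{thm:MP}
Let $a\ge80$, and let $\kappa$ be a threshold function on
$[t_0,t_1]\subset[0,T_*)$. Define
\[
  M(t)=\max_{x\in\T}\,R(t,x)\big(d(t,x)-\kappa(t)\big)_+^{72}.
\]
Then, for $t\in[t_0,t_1]$,
\begin{equation}\label{eq:MP}
  \pi\max_{x\in\T}\big(d(t,x)-\kappa(t)\big)_+^{74}\le M(t)
  \le M(t_0)\exp\Big(-(a-74)\int_{t_0}^t\kappa(s)\,ds\Big).
\end{equation}
\end{theorem}

\subsection{Proof of Theorem \ref{thm:MP}}
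The first inequality follows from Lemma \ref{lem:R}(c) and $\kappa\ge0$.

For the second, consider $Q=R\,V_+^{72}$ along the paths, where
$V=d-\kappa$. Both $Q$ and $\dot Q$ are continuous, so $M$ is Lipschitz.
Fix $t\in(t_0,t_1)$ at which $M$ is differentiable, and a path on which the
maximum is attained at time $t$. Along this path, $M-Q$ is nonnegative and
vanishes at $t$. Hence $M'(t)=\dot Q(t)$. It suffices to show
\begin{equation}\label{eq:goal}
  \dot Q\le-(a-74)\kappa\,Q
\end{equation}
at this point. If $M(t)=0$, both sides vanish. So we assume $R>0$ and $V>0$.

We first use maximality to bound the integral in \eqref{eq:Rdot}. Let $x$ be
the position of the path at time $t$. If $v(h)>0$, the excess at $x+h$
equals $V+v(h)$. Therefore
\[
  R(x+h)\le R\,\Big(1+\frac{v(h)}V\Big)^{-72}.
\]
Together with Lemma \ref{lem:R}(d), this shows that for every $s>0$,
\[
  v(h)>s\quad\Longrightarrow\quad
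  |h|\ge\frac{\pi s^2}{2R}\Big(1+\frac sV\Big)^{36}.
\]
Consequently,
\begin{equation}\label{eq:vplus}
  \int_\R v_+^3\,d\nu=\int_0^\infty3s^2\,\nu\{v>s\}\,ds
  \le\frac{12R}\pi\int_0^\infty\Big(1+\frac sV\Big)^{-36}ds
  =\frac{12}{35\pi}\,V R.
\end{equation}

Next, we combine \eqref{eq:V}, \eqref{eq:Rdot} and \eqref{eq:vplus}:
\[
  \frac{\dot Q}Q\le-(a-2)(V+\kappa)+\frac{8(a+2)}{35\pi}V+36V+72\kappa
  +a\Big(11\sqrt F-\frac{72F}V\Big).
\]
The last parenthesis is at most $\frac{121}{288}V$, whatever the value of
$F$. Thus
\[
  \frac{\dot Q}Q\le-(a-74)\kappa
  -\Big(a-38-\frac{121}{288}a-\frac{8(a+2)}{35\pi}\Big)V.
\]
We have $\frac{121}{288}+\frac8{35\pi}<\frac12$ and $\frac{16}{35\pi}<1$. So
the parenthesis exceeds $\frac a2-39$, which is positive for $a\ge80$. This
proves \eqref{eq:goal}.\qed

\subsection{Global regularity for strong advection}
The two results for $a\ge80$ follow from different choices of the
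threshold function.

\begin{proof}[Proof of Theorem \ref{thm:global}]
Suppose $T_*<\infty$. Choose $t_0\in[0,T_*)$ with $|m|(T_*-t_0)<\pi$, and let
\[
  \kappa(t)=|m|\tan\frac{|m|(t-t_0)}2.
\]
This solves \eqref{eq:kappa} and is bounded on $[t_0,T_*]$. By Theorem
\ref{thm:MP},
\[
  d(t,x)\le\kappa(T_*)+\big(M(t_0)/\pi\big)^{1/74},\qquad t_0\le t<T_*.
\]
This contradicts Theorem \ref{thm:lwp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Fix $t>0$, put $\delta=t^{-\beta}$, and use the threshold function
\[
  \kappa(s)=\frac{2}{2/\delta+t-s},\qquad 0\le s\le t.
\]
It satisfies $\kappa(t)=\delta$ and
$\int_0^t\kappa\,ds=2\log(1+\delta t/2)$. Moreover,
$M(0)\le\max_xR(0,x)\,d(0,x)_+^{72}$, which does not depend on $t$. From
\eqref{eq:MP} we obtain
\begin{equation}\label{eq:ddecay}
  \max_xd(t,x)\le\delta+C(\delta t)^{-(a-74)/37}\le Ct^{-\beta},
\end{equation}
because $(1-\beta)(a-74)/37=\beta$.

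Now let $t\ge1$, and take a path on which $\omega\ne0$. By Lemma
\ref{lem:phase}(b), there is $t_0\in[t/2,t]$ with $|\omega(t_0)|\le4\pi/t$.
Since $\beta<1$, we may use \eqref{eq:ddecay} to apply Lemma
\ref{lem:phase}(c) on $[t_0,t]$ with $B=Ct^{-\beta}$. Hence
$|\omega(t)|\le2Ct^{-\beta}$. For $t\le1$, the estimate follows from
\eqref{eq:reg}.
\end{proof}

\subsection{Global regularity for odd initial data}
Let $a>1$ and $\theta=1/a$. By uniqueness, odd data lead to odd solutions.
Then $m=0$, and $u$ vanishes at $0$ and $\pi$. For $x_0\in\{0,\pi\}$, we
replace the roughness by the linear quantity
\[
  Z(t,x_0)=-\int_0^\infty\frac{\omega(t,x_0+h)}{h^{1+\theta}}\,dh.
\]
Similar weighted integrals are used in \cite{CCF,Chen2}, and we follow
\cite{CCF} in analyzing $Z$ by the Mellin transform.

\begin{lemma}\label{lem:Z}
If $\omega_0$ is odd, then $Z(t,x_0)$ is nonincreasing in $t$, and
\begin{equation}\label{eq:Zrep}
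  Z(t,x_0)=\sin\frac{\pi\theta}2\int_0^\infty
  \frac{d(t,x_0)-z(t,x_0+iy)}{y^{1+\theta}}\,dy.
\end{equation}
\end{lemma}
\begin{proof}
Take the increments $g,v,f,\zeta$ at $x_0$. Then $g(h)=\omega(x_0+h)$ is
odd and $v$ is even. For $0<\re s<1$, write
\[
  \tilde g(s)=\int_0^\infty g(h)h^{-s-1}dh,\qquad
  c(s)=\int_0^\infty\zeta(iy)y^{-s-1}dy,
\]
and define $\tilde v$ and $\tilde f$ in the same way as $\tilde g$. We have
$\zeta(\pm h)=v(h)\mp ig(h)$. Rotating both half-lines to the imaginary
axis gives $\tilde v\mp i\tilde g=e^{\mp i\pi s/2}c$. Hence
\[
  \tilde g=c\,\sin\frac{\pi s}2,\qquad \tilde v=c\,\cos\frac{\pi s}2,
  \qquad\text{and also}\qquad \tilde f=\frac{\tilde v}{1+s}.
\]
The first identity at $s=\theta$ is \eqref{eq:Zrep}.

Next, we use \eqref{eq:main} and integrate by parts. As
$a(1+\theta)=1+a$,
\[
  \frac{dZ}{dt}=-(1+a)\int_0^\infty g\,(v-f)\,h^{-1-\theta}\,dh.
\]
By Plancherel's theorem for the Mellin transform, with
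$s=\frac\theta2+i\xi$, the integral equals
\begin{multline*}
  \frac1{2\pi}\int_\R\re\Big(\frac{s}{1+s}\,
  \sin\frac{\pi\bar s}2\,\cos\frac{\pi s}2\Big)|c(s)|^2\,d\xi\\
  =\frac1{4\pi}\int_\R
  \Big[\Big(\frac\theta2+|s|^2\Big)\sin\frac{\pi\theta}2+\xi\sinh\pi\xi\Big]
  \frac{|c(s)|^2}{|1+s|^2}\,d\xi.
\end{multline*}
This is nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
Suppose $T_*<\infty$. By \eqref{eq:compress} and the invariance of
$\{d\le0\}$, we have $d\le0$ at every zero of $\omega(t,\cdot)$ other than
$0$ and $\pi$. Proposition \ref{prop:zero} then shows that
\begin{equation}\label{eq:B}
  B(t)\coloneqq\max\{d(t,0),d(t,\pi)\}\ge\frac2{T_*-t}.
\end{equation}
In particular, $B$ is the maximum of $d$ over the zeros of $\omega$.

Fix $t$, and write $z=\Phi(e^{ix})$ with $\Phi(q)=\sum_{n\ge1}z_nq^n$. The
function $\Phi$ is not constant, and its coefficients are real because
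$\omega$ is odd. Consider the largest real number in the image of the
closed unit disc. By the open mapping theorem, it is attained only on the
unit circle, and therefore at a zero of $\omega$. So it equals $B$, and
$\Phi$ maps the open disc into $\mathbb C\setminus[B,\infty)$.

The Koebe function $K(q)=4Bq/(1+q)^2$ maps the disc conformally onto this
slit plane. It maps $(-1,1)$ increasingly onto $(-\infty,B)$. The Schwarz
lemma, applied to $K^{-1}\circ\Phi$, gives $\Phi(\pm e^{-y})\le K(e^{-y})$.
In other words,
\[
  B-z(t,x_0+iy)\ge B\tanh^2\frac y2,\qquad x_0\in\{0,\pi\},\quad y>0.
\]
Choose $x_0$ with $d(t,x_0)=B(t)$. By Lemma \ref{lem:Z},
\[
  B(t)\,\sin\frac{\pi\theta}2\int_0^\infty\frac{\tanh^2(y/2)}{y^{1+\theta}}\,dy
  \le Z(t,x_0)\le\max\{Z(0,0),Z(0,\pi)\}.
\]
So $B$ is bounded on $[0,T_*)$, which contradicts \eqref{eq:B}.
\end{proof}

\end{document}
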